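\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypotheses}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\ua}{\underline{\alpha}}
\newcommand{\uE}{\underline{E}}
\newcommand{\uf}{\underline{f}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}

\title{\bf Nonconcave Spectra and Failure of the\\ Multifractal Formalism at Positive Moments\\ for Typical Self-Similar Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
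The multifractal formalism asserts that the dimension of the set where a measure has a given local dimension is the Legendre transform of the $L^q$ spectrum. For self-similar measures with overlaps it is known to fail in the range of negative $q$. Whether it always holds in the range of positive $q$ has remained open. We show that it does not, and that the failure is typical.

We consider self-similar measures on $\R^d$ with contraction ratios less than $1/2$ whose similarity dimension exceeds $d$ and which have a weight $p_i$ larger than the $d$-th power of the corresponding ratio. For almost every choice of translations the $L^q$ spectrum has a corner at some $q_0>1$, and the formalism fails at every local dimension strictly between the two slopes at the corner. On an explicit initial part of this interval we compute the multifractal spectrum exactly. The spectrum is not concave. The conclusions hold both for local dimensions and for lower local dimensions. For almost every contraction ratio in $(1/2,1)$, the formalism also fails for an interval of biased Bernoulli convolutions.

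The phenomenon is a nonequivalence of ensembles in the sense of Ellis, Haven, and Turkington. Two phases coexist at $q_0$, and overlaps prevent them from being mixed across scales.
\end{abstract}

\noindent
{\it Mathematics Subject Classification.} Primary 28A80, Secondary 28A78, 82B26.

\tableofcontents

\section{Introduction}

\subsection{Overview}

A singular measure can scale at different rates near different points. The multifractal spectrum $f(\alpha)$ is the Hausdorff dimension of the set of points where the rate equals $\alpha$. It is hard to compute directly, and the usual substitute is the Legendre transform $\tau^*$ of the $L^q$ spectrum $\tau$, which is defined through moment sums. The identity $f=\tau^*$ is known as the multifractal formalism \cite{HJKPS}.

For self-similar measures the formalism is a theorem when the pieces are separated \cite{AP,CM}. With overlaps it can fail on the decreasing part of the spectrum, which corresponds to $q<0$ \cite{HL,Tes}. On the increasing part the known results are positive. Feng and Lau \cite{FL} proved the formalism on that whole part under the weak separation condition, and this was extended to further algebraic classes in \cite{BF21,Fe12}. With no separation assumption, Feng \cite{Fe07} proved it at $\alpha=\tau'(q)$ whenever $q\ge1$ and $\tau$ is differentiable at $q$. Partial results for typical parameters are in \cite{BF13,JSS}. These works leave open the following question, for which we refer to \cite{BF21}.

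\medskip
\noindent{\bf Question.} Does every self-similar measure satisfy $f(\alpha)=\tau^*(\alpha)$ for all $\alpha$ between $\tau'(\infty)$ and $\tau'(0+)$?
\medskip

Shmerkin \cite{Sh} computed $\tau(q)$ for $q>1$ for exponentially separated systems on the line. His formula often has a corner, and Feng's theorem gives no information between the two slopes at a corner. We prove that for typical parameters the formalism is false there. Thus the answer to the question is no.

Our starting point is the work of Ellis, Haven, and Turkington \cite{EHT} on statistical models of turbulence. They show that the canonical ensemble detects only the concave hull of the microcanonical entropy. A value of the constraint at which the entropy has no supporting line is realized by no canonical equilibrium state. A corner of the free energy therefore admits two explanations. If the coexisting phases can be mixed at no cost, the entropy has an affine segment. If the interaction has long range, mixing may be costly, and the entropy may then lie strictly below that segment.

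We interpret our results through this dichotomy, with $\tau$ as the free energy and $f$ as the entropy. The analogy itself is classical, and nonconcave entropies in multifractals are discussed in \cite{TB}. Our contribution is to show that overlaps act as a long-range interaction between scales, and to bound from below the cost of mixing. We use the language of \cite{EHT}, but do not invoke its theorems.

\subsection{Ensembles for a Self-Similar Measure}

Let $A$ be a finite set with at least two elements. For $i\in A$ let $\vphi_i(x)=\lambda_iO_ix+t_i$ be a similarity of $\R^d$, where $0<\lambda_i<1$ and $O_i$ is orthogonal. Let $p=(p_i)$ be a probability vector with positive entries. For a word $u=u_1\cdots u_n$ we write $\vphi_u=\vphi_{u_1}\circ\cdots\circ\vphi_{u_n}$, and $\lambda_u$, $p_u$ for the corresponding products. The coding map is
\[
\pi(\omega)=\lim_{n\to\infty}\vphi_{\omega_1\cdots\omega_n}(0),\qquad \omega\in A^\N .
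\]
Its image is the attractor $K$, and the image of $p^\N$ under $\pi$ is the self-similar measure $\mu$. Denoting image measures by $\vphi_i\mu$, we have $\mu=\sum_ip_i\,\vphi_i\mu$.

The microcanonical description fixes the scaling exponent. With $B(x,r)$ the closed ball, define for $x\in K$
\[
\ua(x)=\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}.
\]
Let $\uE(\alpha)=\{x\in K:\ua(x)=\alpha\}$, and let $E(\alpha)$ be the subset on which the limit exists. Writing $\dim$ for Hausdorff dimension, we set
\[
f(\alpha)=\dim E(\alpha),\qquad \uf(\alpha)=\dim\uE(\alpha).
\]

The canonical description replaces the constraint by a multiplier $q\ge0$. Let $S_q(r)=\sum_Q\mu(Q)^q$, the sum being over the cubes of positive measure in the grid of side $r$. Define
\[
\tau(q)=\liminf_{r\to0}\frac{\log S_q(r)}{\log r},\qquad
\tau^*(\alpha)=\inf_{q\ge0}\{q\alpha-\tau(q)\}.
\]
The function $\tau$ is concave, and it is standard that $f\le\uf\le\tau^*$. For the values of $\alpha$ studied below, the infimum is attained at a point $q_0>1$. Admitting negative $q$ would therefore not change it.

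Both descriptions have symbolic versions, which ignore overlaps. Define $T(q)$ by
\[
\sum_{i\in A}p_i^q\lambda_i^{-T(q)}=1,
\]
and let $\sigma(\alpha)=\inf_q\{q\alpha-T(q)\}$. The function $T$ is analytic and concave, with $T(1)=0$ and
\[
T'(1)=\frac{\sum_ip_i\log p_i}{\sum_ip_i\log\lambda_i},\qquad
T'(\infty)=\min_{i}\frac{\log p_i}{\log\lambda_i}.
\]
The number $T'(1)$ is the similarity dimension of $\mu$.

\subsection{Equivalence and Nonequivalence of Ensembles}\label{sec:intro3}

The case of interest is
\begin{equation}\label{eq:coex}
T'(\infty)<d<T'(1).
\end{equation}
Then $T$ is strictly concave, and there is a unique $q_0>1$ with $T(q_0)=d(q_0-1)$. Put
\begin{equation}\label{eq:ell}
\alpha_0=T'(q_0)<d,\qquad \ell(\alpha)=q_0\alpha-d(q_0-1).
\end{equation}
The line $\ell$ is tangent to $\sigma$ at $\alpha_0$ and passes through $(d,d)$. On $[\alpha_0,d]$ the function $\sigma$ is positive, strictly increasing, and strictly concave, and $\sigma<\ell$ on $(\alpha_0,d]$.

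Suppose that all $\lambda_i<1/2$. For Lebesgue-almost every $(t_i)$ and every $p$ satisfying (\ref{eq:coex}), we prove the following.
\begin{enumerate}
\item {\bf Coexistence.} For $q>1$, $\tau(q)=\min\{T(q),d(q-1)\}$. Hence $\tau^*=\ell$ on $[\alpha_0,d]$ [Theorem \ref{thm:tau}].
\item {\bf Nonequivalence.} For every $\alpha\in(\alpha_0,d)$,
\[
f(\alpha)\le\uf(\alpha)\le\max\{\sigma(\alpha),\,2\ell(\alpha)-d\}<\tau^*(\alpha)
\]
[Theorems \ref{thm:upper} and \ref{thm:main}].
\item {\bf Exact entropy.} There is an explicit $\alpha_1\in(\alpha_0,d)$ such that $f=\uf=\sigma$ on $(\alpha_0,\alpha_1]$. Since $f(d)=\uf(d)=d$, neither spectrum is concave [Theorem \ref{thm:main}].
\end{enumerate}
The formula in item 1 is due to Falconer \cite{Fal99} for $q\le2$ and to Shmerkin \cite{Sh} for $d=1$; see \cite{CS} for results in higher dimensions. Our method gives a short proof for all $q>1$ and all $d$. To our knowledge items 2 and 3 are new.

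The following heuristic explains item 2. At $q_0$ there is a condensed phase, with exponent $\alpha_0$, in which a single cylinder supplies the mass of a ball. There is also a diffuse phase, with exponent $d$, in which exponentially many cylinders contribute. To obtain an intermediate exponent $\alpha$, one would use each phase on a fraction of the scales. If the condensed phase comes first, the exponent drops below $\alpha$ on the way, and the point is not in $\uE(\alpha)$. If the diffuse phase comes first, different cylinders must later become heavy at the same place. Each does so on a set of codimension at least $d-\ell(\alpha)$. For typical parameters the codimensions of two such sets should add, which gives the bound $2\ell(\alpha)-d$.

The obstacle to a proof is that the two heavy sets depend on the parameter over which one wants to average. We remove it by dominating the canonical ensemble by a product measure drawn from a countable family that does not depend on the parameter.

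\subsection{An Example of a Nonconcave Spectrum}

The Bernoulli convolution $\mu_{\lambda,p}$ is the law of $\sum_{n\ge0}\pm\lambda^n$, where the signs are independent and $+$ has probability $p\ge1/2$. Here (\ref{eq:coex}) reads
\begin{equation}\label{eq:bern}
p>\lambda,\qquad -p\log p-(1-p)\log(1-p)>\log(1/\lambda).
\end{equation}
Items 1--3 hold for almost every $\lambda\in(1/2,0.668)$ and every such $p$ [Corollary \ref{cor:bern}]. For $p=0.7$ and $\lambda$ near $0.6$ one finds $q_0\approx2.67$, $\alpha_0\approx0.85$, and $\alpha_1\approx0.98$. For typical such $\lambda$ the formalism predicts $f(0.95)\approx0.87$, while the true value is about $0.83$.

\subsection{Contents of This Paper}

Section 2 introduces the families of systems that we treat and identifies a set of parameters of full measure. The rest of the argument is deterministic. Section 3 analyzes the canonical ensemble and computes $\tau$. Section 4 bounds the microcanonical entropy and identifies it where the bound is sharp. Section 5 compares the two ensembles.

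\section{Transversal Families and Good Parameters}

We let the similarities depend on a parameter $\theta$ and write $\pi_\theta$ for the coding map.

\begin{hyp}\label{hyp}\mbox{}
\begin{itemize}
\item {\bf Parameter space.} $(\Theta,P)$ is a finite measure space, and each $\vphi_i$ depends measurably on $\theta\in\Theta$.
\item {\bf Transversality.} There exist $\gamma\in(0,d]$ and $C<\infty$ such that, whenever $\omega,\omega'\in A^\N$ have different first letters,
\begin{equation}\label{eq:trans}
P\{\theta:|\pi_\theta(\omega)-\pi_\theta(\omega')|\le r\}\le Cr^\gamma\quad\text{for all }r>0.
\end{equation}
\item {\bf Exponent.} Either $\gamma=d$ or $d=1$.
\end{itemize}
\end{hyp}

The transversality of the next two families is well known \cite{Fal88,So95,So98}. We recall the reasons.

\begin{example}\label{ex}
(a) {\bf Translations.} Fix the $O_i$ and ratios $\lambda_i\le\lambda<1/2$. Let $P$ be Lebesgue measure on a cube of translation vectors $(t_i)\in(\R^d)^A$. If $\omega_1=i\ne j=\omega'_1$, then $\pi_\theta(\omega)-\pi_\theta(\omega')$ is linear in the translations. The coefficients of $t_i$ and $t_j$ are matrices $I+F_i$ and $-I+F_j$ with $\|F_i\|+\|F_j\|\le2\lambda/(1-\lambda)$. One of $F_i,F_j$ thus has norm at most $\lambda/(1-\lambda)<1$. Integrating first in the corresponding translation gives (\ref{eq:trans}) with $\gamma=d$.

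Condition (\ref{eq:coex}) can be met in every dimension. Take equal ratios $\lambda$, choose one weight in $(\lambda^d,1)$, and divide the remaining mass equally among sufficiently many letters.

(b) {\bf Bernoulli convolutions.} Let $\vphi_\pm(x)=\lambda x\pm1$, and let $P$ be Lebesgue measure on a compact interval $\Theta\subset(0,1)$ of ratios $\lambda$. The difference in (\ref{eq:trans}) equals $\pm2g(\lambda)$, where $g(x)=1+\sum_{n\ge1}g_nx^n$ with $g_n\in\{-1,0,1\}$. These series form a compact family of nonzero analytic functions on the unit disk. Hence there exist $k\ge1$ and $c>0$ with $\max_{0\le j\le k}|g^{(j)}(x)|\ge2c$ for all such $g$ and all $x\in\Theta$.

Derivatives of each order are uniformly bounded on $\Theta$. So $\Theta$ splits into a bounded number of intervals, on each of which $|g^{(j)}|\ge c$ for some $j\le k$. On such an interval the set $\{|g|\le r\}$ has measure $O(r^{1/j})$ if $j\ge1$, by the standard sublevel set inequality. It is empty for $r<c$ if $j=0$. This gives (\ref{eq:trans}) with $\gamma=1/k$. No such series has a multiple zero in $(0,0.668)$ \cite{SS}, so $\gamma=1$ is admissible when $\Theta\subset(0,0.668)$.
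\end{example}

A {\it block measure} is the law $\eta$ on $A^\N$ of an infinite concatenation of independent random words, each drawn from one finite set of nonempty words according to one rational probability vector. There are countably many block measures, and their definition does not involve $\theta$.

A system on the line is {\it exponentially separated} if there is $c>0$ such that, for infinitely many $n$, any two distinct words $u,v$ of length $n$ for which $\vphi_u$ and $\vphi_v$ have the same linear part satisfy $|\vphi_u(0)-\vphi_v(0)|\ge c^n$.

\begin{lemma}\label{lem:good}
Assume Hypotheses {\rm\ref{hyp}}. Then $P$-almost every $\theta$ has the following properties.

{\rm(a)} For every block measure $\eta$ and every $\ve>0$ there is $C<\infty$ such that the image $\nu$ of $\eta$ under $\pi_\theta$ satisfies
\begin{equation}\label{eq:pair}
\sum_{i\ne j}(\vphi_i\nu\times\vphi_j\nu)\{(z,z'):|z-z'|\le r\}\le Cr^{\gamma-\ve}\quad\text{for }0<r\le1.
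\end{equation}

{\rm(b)} If $d=1$, the system is exponentially separated.
\end{lemma}

\begin{proof}
(a) Let $V_\theta(r)$ be the left side of (\ref{eq:pair}). Since $\vphi_i(\pi_\theta(\omega))=\pi_\theta(i\omega)$, Fubini's theorem and (\ref{eq:trans}) give $\int V_\theta(r)\,dP\le Cr^\gamma$. Therefore $\sum_{n\ge0}2^{n(\gamma-\ve)}V_\theta(2^{-n})$ is finite almost everywhere. As $V_\theta$ is nondecreasing, (\ref{eq:pair}) follows. It suffices to consider countably many pairs $(\eta,\ve)$.

(b) Fix $\omega\in A^\N$ and $c>0$ with $|A|^2c^\gamma<1$. By (\ref{eq:trans}) and the Borel--Cantelli lemma, for almost every $\theta$ and all large $n$ we have $|\pi_\theta(u\omega)-\pi_\theta(v\omega)|>c^n$ whenever $u,v$ have the same length, at most $n$, and different first letters. Removing the common prefix of two distinct words $u,v$ of length $n$, we obtain $|\vphi_u(z)-\vphi_v(z)|\ge(c\min_i\lambda_i)^n$ at $z=\pi_\theta(\omega)$. When the linear parts agree, the left side does not depend on $z$.
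\end{proof}

We call $\theta$ {\it good} if it has properties (a) and (b). This notion does not involve the weights $p$.

\section{Canonical Ensemble: Domination and Free Energy}

In this section and the next we assume Hypotheses \ref{hyp} and fix a good parameter. In this section $p$ is arbitrary. The letters $C$ and $c$ denote positive constants that may depend on the system, the weights, and the exponents under discussion, but not on points, radii, or words. We set
\[
\lambda_-=\min_i\lambda_i,\qquad\lambda_+=\max_i\lambda_i,\qquad D=1+\operatorname{diam}K .
\]
For $0<\delta<1$, let $\C_\delta$ be the set of words $u$ with $\lambda_u\le\delta$ that have no proper prefix with this property. The cylinders of these words partition $A^\N$, and $\lambda_-\delta<\lambda_u\le\delta$ for $u\in\C_\delta$.

For $q>1$ and fixed $L>0$ we have
\begin{equation}\label{eq:corr}
\int\mu(B(x,Lr))^{q-1}\,\mu(dx)\le CS_q(r).
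\end{equation}
Indeed, for $x$ in a grid cube $Q$ the ball lies in a union $Q^*$ of a bounded number of nearby cubes, so the integral is at most $\sum_Q\mu(Q^*)^q$.

The first proposition dominates the canonical weights by a block measure. The use of Jensen's inequality comes from the submultiplicativity argument of Peres and Solomyak \cite{PS}, and one-sided Gibbs bounds of this type were obtained by Feng \cite{Fe07}. What matters here is that the dominating measure satisfies (\ref{eq:pair}).

\begin{prop}\label{prop:dom}
Let $q>1$ and $\ve>0$. There exist a block measure $\eta$ and constants $C,L$ such that its image $\nu$ under $\pi$ satisfies
\begin{equation}\label{eq:dom}
\mu(B(x,r))^q\le Cr^{\tau(q)-\ve}\,\nu(B(x,Lr))\quad\text{for }x\in\R^d,\ 0<r\le1/\lambda_- .
\end{equation}
\end{prop}

\begin{proof}
Put $s=\tau(q)-\ve$. For $u\in\C_\delta$ let $\xi_u$ be the $\mu$-measure of the closed $(D+2)\delta$-neighborhood of $\vphi_u(K)$. Then $\xi_u\le\mu(B(y,(2D+2)\delta))$ for every $y\in\vphi_u(K)$. Since $\mu=\sum_{u\in\C_\delta}p_u\,\vphi_u\mu$, the bound (\ref{eq:corr}) yields
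\[
\sum_{u\in\C_\delta}p_u\xi_u^{q-1}\lambda_u^{-s}\le C\delta^{-s}S_q(\delta)
\]
with $C$ independent of $\delta$. The right side tends to $0$ with $\delta$, because $s<\tau(q)$. Fix $\delta$ for which it is less than $1$, and choose a rational probability vector $(v_u)_{u\in\C_\delta}$ with $v_u\ge p_u\xi_u^{q-1}\lambda_u^{-s}$. Let $\eta$ be the corresponding block measure, so that $\nu=\sum_uv_u\,\vphi_u\nu$.

Let $r\le\delta$, and let $U$ be the set of $u\in\C_\delta$ for which $\vphi_u(K)$ meets $B(x,r)$. If $u,u'\in U$, then $\vphi_{u'}(K)$ lies in the neighborhood that defines $\xi_u$. Hence $\sum_{u'\in U}p_{u'}\le\xi_u$ for each $u\in U$. By Jensen's inequality,
\begin{align*}
\mu(B(x,r))^q&=\Big(\sum_{u\in U}p_u\,\mu(B(\vphi_u^{-1}x,r/\lambda_u))\Big)^q\\
&\le\sum_{u\in\C_\delta}p_u\xi_u^{q-1}\,\mu(B(\vphi_u^{-1}x,r/\lambda_u))^q .
\end{align*}
Thus $G(x,r)=r^{-s}\mu(B(x,r))^q$ satisfies
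\begin{equation}\label{eq:rec}
G(x,r)\le\sum_{u\in\C_\delta}v_u\,G(\vphi_u^{-1}x,r/\lambda_u)\quad\text{for }r\le\delta .
\end{equation}
The function $H(x,r)=\nu(B(x,Lr))$, with $L=1+D/\delta$, satisfies the same relation with equality.

Suppose that $\delta<r\le1/\lambda_-$. If $B(x,r)$ misses $K$, then $G(x,r)=0$. Otherwise $K\subset B(x,Lr)$ and $H(x,r)=1$. So $G\le CH$ in this range. For $r\le\delta$ the radii on the right of (\ref{eq:rec}) lie in $[r/\delta,1/\lambda_-]$. Induction on $k$ therefore gives $G\le CH$, with the same $C$, for $\delta^k<r\le1/\lambda_-$ and every $k$.
\end{proof}

We next measure the extent to which two different first letters both contribute to a ball. For $0<\rho\le1$ define
\[
b(y,\rho)=\text{the second largest of the numbers }p_i\,(\vphi_i\mu)(B(y,\rho)),\ i\in A,
\]
where ties are counted with multiplicity. For $1<\rho\le1/\lambda_-$ define $b(y,\rho)=\mu(B(y,\rho))$. In both cases $b(y,\rho)\le\mu(B(y,\rho))$. The following lemma is the precise form of the addition of codimensions described in Section \ref{sec:intro3}.

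\begin{lemma}\label{lem:count}
Let $q>1$ and $\ve>0$. There is $C<\infty$ such that, for all $0<\rho\le1/\lambda_-$ and $h>0$, the set $\{y:b(y,\rho)\ge h\}$ can be covered by at most
\[
C\rho^{\gamma+2\tau(q)-\ve}h^{-2q}
\]
balls of radius $\rho$.
\end{lemma}

\begin{proof}
The set lies within distance $\rho$ of $K$, and it is empty if $h>1$. The assertion is therefore clear when $\rho$ is bounded below.

Apply Proposition \ref{prop:dom} with $\ve/3$, and assume that $\rho\le1$ and $2L\rho\le1$. Let $Y$ be a maximal $\rho$-separated subset of $\{y:b(y,\rho)\ge h\}$. The balls $B(y,\rho)$, $y\in Y$, cover that set. For each $y\in Y$ there are two letters $i$ with $\mu(B(\vphi_i^{-1}y,\rho/\lambda_i))\ge h$. By (\ref{eq:dom}), both satisfy
\[
(\vphi_i\nu)(B(y,L\rho))\ge ch^q\rho^{-\tau(q)+\ve/3}.
\]
The balls $B(y,L\rho)$, $y\in Y$, have bounded overlap. Multiplying the two inequalities and summing over $Y$, we get
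\[
|Y|\,h^{2q}\rho^{-2\tau(q)+2\ve/3}\le C\sum_{i\ne j}(\vphi_i\nu\times\vphi_j\nu)\{|z-z'|\le2L\rho\}\le C\rho^{\gamma-\ve/3},
\]
where the last step is (\ref{eq:pair}).
\end{proof}

Up to a logarithmic factor, the mass of any ball is captured by $b$ after a single prefix has been removed. To state this, let $n\ge1$ and $r=2^{-n}$. Let $N$ be the least integer $N\ge2$ with $\lambda_+^N<r$, so that $N\le Cn$. Let $\U_n$ be the set of words $u$ of length at most $N$, including the empty word, with $\lambda_u\ge\lambda_-r$. For every probability vector $w$ on $A$,
\begin{equation}\label{eq:sum}
\sum_{u\in\U_n}w_u\le N+1\le Cn .
\end{equation}

\begin{lemma}\label{lem:tree}
For every $x\in\R^d$ and $r=2^{-n}$, $n\ge1$, there exists $u\in\U_n$ such that
\[
p_u\,b(\vphi_u^{-1}x,r/\lambda_u)\ge\frac cn\,\mu(B(x,r)).
\]
\end{lemma}

\begin{proof}
Let $m(u)=p_u\,\mu(B(\vphi_u^{-1}x,r/\lambda_u))$, so that $m(u)=\sum_im(ui)$. Start from the empty word. As long as $\lambda_u\ge r$ and some letter $i$ satisfies $m(ui)\ge(1-1/N)m(u)$, replace $u$ by $ui$. The procedure stops after at most $N$ steps, at a word $u\in\U_n$ with
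\[
m(u)\ge(1-1/N)^N\mu(B(x,r))\ge\tfrac14\,\mu(B(x,r)).
\]
If $\lambda_u<r$, the left side of the asserted inequality equals $m(u)$. If $\lambda_u\ge r$, it equals the second largest of the numbers $m(ui)$. In that case the largest is less than $(1-1/N)m(u)$, so the second largest is at least $m(u)/(N|A|)$.
\end{proof}

Part (a) of the next theorem identifies the free energy. Part (b) is a standard consequence, which will be applied to tilted weights in Section 4.

\begin{thm}\label{thm:tau}
For every good parameter and every $p$ the following hold.

{\rm(a)} $\tau(q)=\min\{T(q),d(q-1)\}$ for all $q>1$.

{\rm(b)} $\ua(x)\ge\min\{T'(1),d\}$ for $\mu$-almost every $x$. Consequently every set of smaller Hausdorff dimension is $\mu$-null.
\end{thm}

\begin{proof}
(a) Theorem 6.6 of \cite{Sh} states that this formula holds for every exponentially separated system on the line. By Lemma \ref{lem:good}(b), that covers the case $\gamma<d=1$. We prove the formula directly when $\gamma=d$.

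Since $K$ meets $O(r^{-d})$ grid cubes, H\"older's inequality gives $\tau(q)\le d(q-1)$. For each $u\in\C_r$ some grid cube carries a fixed fraction of the measure $\vphi_u\mu$. Hence $S_q(r)\ge c\sum_{u\in\C_r}p_u^q\ge cr^{T(q)}$, and so $\tau(q)\le T(q)$.

Suppose that $\tau=\tau(q)<\min\{T(q),d(q-1)\}$. We can then choose $a$ with $\tau/(q-1)<a<(d+\tau)/q$, and next $\ve>0$ and $s$ with
\[
\tau<s\le\min\{T(q),\ a(q-1),\ d+2\tau-qa-\ve\}.
\]
Consider $J(\rho)=\rho^{-d}\int b(y,\rho)^q\,dy$ for $0<\rho\le1/\lambda_-$. The set where $b<\rho^a$ contributes at most
\[
\rho^{a(q-1)-d}\int\mu(B(y,\rho))\,dy=C\rho^{a(q-1)}.
\]
For $k\ge0$, Lemma \ref{lem:count} shows that the set where $2^k\rho^a\le b<2^{k+1}\rho^a$ contributes at most $C2^{-kq}\rho^{d+2\tau-qa-\ve}$. Thus $J(\rho)\le C\rho^s$.

Let $r=2^{-n}$. Lemma \ref{lem:tree} and a change of variables give
\[
r^{-d}\int\mu(B(x,r))^q\,dx\le Cn^q\sum_{u\in\U_n}p_u^qJ(r/\lambda_u)\le Cn^qr^s\sum_{u\in\U_n}p_u^q\lambda_u^{-T(q)}\le Cn^{q+1}r^s,
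\]
where we used $s\le T(q)$ and (\ref{eq:sum}). The left side is at least $cS_q(r')$ whenever $r/(2\sqrt d)\le r'\le r/\sqrt d$. It follows that $\tau\ge s$, a contradiction.

(b) Let $q>1$ and $a<\tau(q)/(q-1)$. By Markov's inequality and (\ref{eq:corr}),
\[
\mu\{x:\mu(B(x,r))\ge r^a\}\le Cr^{-a(q-1)}S_q(r),
\]
which is summable along $r=2^{-n}$. Hence $\ua\ge a$ almost everywhere. By part (a), $\tau(q)/(q-1)\to\min\{T'(1),d\}$ as $q\downarrow1$. The last assertion is the mass distribution principle.
\end{proof}

\section{Microcanonical Ensemble: Bounds and Exact Values}

We now also assume (\ref{eq:coex}). By Theorem \ref{thm:tau}, $\tau(q_0)=d(q_0-1)$, and the left and right derivatives of $\tau$ at $q_0$ are $d$ and $\alpha_0$. Since $\tau$ is concave,
\begin{equation}\label{eq:hull}
\tau^*(\alpha)=\ell(\alpha)\quad\text{for }\alpha_0\le\alpha\le d .
\end{equation}
On this interval define
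\[
\Phi(\alpha)=\max\{\sigma(\alpha),\,2\ell(\alpha)-\gamma\}.
\]
This function is positive, continuous, and strictly increasing.

For $\alpha\in[\alpha_0,d]$ there is a unique $\beta\in(1,q_0]$ with $T'(\beta)=\alpha$. We have $\sigma(\alpha)=\beta\alpha-T(\beta)$, and
\begin{equation}\label{eq:w}
w_i=p_i^\beta\lambda_i^{-T(\beta)}
\end{equation}
is a probability vector. Differentiating the equation that defines $T$ gives
\begin{equation}\label{eq:wids}
\frac{\sum_iw_i\log p_i}{\sum_iw_i\log\lambda_i}=\alpha,\qquad
\frac{\sum_iw_i\log w_i}{\sum_iw_i\log\lambda_i}=\sigma(\alpha).
\end{equation}

The next theorem is the central estimate. Its proof uses two multipliers. The prefix supplied by Lemma \ref{lem:tree} is summed at $\beta$, and the remaining scales are estimated at the coexistence value $q_0$. The constraint on the local dimension prevents a heavy prefix from compensating for a light remainder.

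\begin{thm}\label{thm:upper}
For every $\alpha\in[\alpha_0,d)$,
\[
\dim\{x\in K:\ua(x)\le\alpha\}\le\Phi(\alpha).
\]
\end{thm}

\begin{proof}
By the continuity of $\Phi$, it suffices to prove that $X=\{x\in K:\ua(x)<\alpha\}$ has dimension at most $\Phi(\alpha)$ for every $\alpha\in[\alpha_0,d]$.

Let $x\in X$. The sequence $M_n=2^{n\alpha}\mu(B(x,2^{-n}))$ is unbounded. Hence there are infinitely many $n\ge1$ with
\[
M_n\ge\max\{1,M_0,\dots,M_{n-1}\}.
\]
Fix such an $n$ and put $r=2^{-n}$. Comparing radii with powers of $2$, we have
\begin{equation}\label{eq:record}
\mu(B(x,R))\le2^\alpha M_nR^\alpha\quad\text{for all }R\ge r.
\end{equation}

Take $u\in\U_n$ from Lemma \ref{lem:tree}, and write $y=\vphi_u^{-1}x$ and $\rho_u=r/\lambda_u$. Then
\begin{equation}\label{eq:bu}
b(y,\rho_u)\ge\frac cn\,M_n\,\rho_u^\alpha\,\frac{\lambda_u^\alpha}{p_u}.
\end{equation}
In particular $\vphi_u(K)$ meets $B(x,r)$. Since $r\le\lambda_u/\lambda_-$, it lies in $B(x,R)$ with $R=(D+1/\lambda_-)\lambda_u\ge r$. By (\ref{eq:record}),
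\[
p_u\le\mu(B(x,R))\le CM_n\lambda_u^\alpha .
\]
Inserting first $M_n\ge1$ and then this last bound into (\ref{eq:bu}), we find
\[
b(y,\rho_u)\ge h_u:=\frac cn\,\rho_u^\alpha\max\{1,\lambda_u^\alpha/p_u\},
\]
with $c$ independent of $x$, $n$, and $u$. We have shown that every point of $X$ belongs to infinitely many of the sets
\[
X_n=\bigcup_{u\in\U_n}\vphi_u\big(\{y:b(y,\rho_u)\ge h_u\}\big).
\]

Fix $\ve>0$ and apply Lemma \ref{lem:count} with $q=q_0$. Since $q_0\alpha-\tau(q_0)=\ell(\alpha)$, the part of $X_n$ indexed by $u$ is covered by at most
\begin{equation}\label{eq:cover}
Cn^{2q_0}\,\rho_u^{\gamma-2\ell(\alpha)-\ve}\,\min\{1,p_u\lambda_u^{-\alpha}\}^{2q_0}
\end{equation}
balls of radius $\lambda_u\rho_u=r$. Because $0\le\beta\le2q_0$, the last factor is at most
\[
(p_u\lambda_u^{-\alpha})^\beta=w_u\lambda_u^{-\sigma(\alpha)}\le w_u\lambda_u^{-\Phi(\alpha)}.
\]
Because $r\le\rho_u\le1/\lambda_-$, the power of $\rho_u$ in (\ref{eq:cover}) is at most $C\rho_u^{-\Phi(\alpha)}r^{-\ve}$. Thus (\ref{eq:cover}) is at most $Cn^{2q_0}r^{-\Phi(\alpha)-\ve}w_u$.

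Summing over $u$ by means of (\ref{eq:sum}), we cover $X_n$ by at most $Cn^{2q_0+1}2^{n(\Phi(\alpha)+\ve)}$ balls of radius $2^{-n}$. Therefore $X$ has zero Hausdorff measure in dimension $\Phi(\alpha)+2\ve$. Letting $\ve\to0$ finishes the proof.
\end{proof}

The bound is attained whenever the first term in the definition of $\Phi$ is the larger one.

\begin{thm}\label{thm:exact}
{\rm(a)} If $\alpha\in(\alpha_0,d)$ and $\sigma(\alpha)\ge2\ell(\alpha)-\gamma$, then $f(\alpha)=\uf(\alpha)=\sigma(\alpha)$.

{\rm(b)} $f(d)=\uf(d)=d$.
\end{thm}

\begin{proof}
(a) Theorem \ref{thm:upper} gives $f(\alpha)\le\uf(\alpha)\le\sigma(\alpha)$. For the lower bound, let $\mu_w$ be the self-similar measure with the weights (\ref{eq:w}). By (\ref{eq:wids}) its similarity dimension is $\sigma(\alpha)$, which is less than $d$. Theorem \ref{thm:tau}(b), applied to $w$, shows that sets of dimension less than $\sigma(\alpha)$ are $\mu_w$-null.

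For $\alpha_0\le a<\alpha$, the set $\{\ua\le a\}$ has dimension at most $\Phi(a)<\Phi(\alpha)=\sigma(\alpha)$. Hence $\ua(x)\ge\alpha$ for $\mu_w$-almost every $x$.

On the other hand, if $u=\omega_1\cdots\omega_n$, then $\mu(B(\pi(\omega),D\lambda_u))\ge p_u$. By the strong law of large numbers and (\ref{eq:wids}), $\log p_u/\log\lambda_u\to\alpha$ for $w^\N$-almost every $\omega$. Successive radii $D\lambda_u$ have ratio at least $\lambda_-$. So the upper local dimension of $\mu$ is at most $\alpha$ at $\mu_w$-almost every point. It follows that $\mu_w(E(\alpha))=1$, whence $f(\alpha)\ge\sigma(\alpha)$.

(b) By Theorem \ref{thm:tau}(b) and (\ref{eq:coex}), $\ua\ge d$ holds $\mu$-almost everywhere. The upper local dimension of any finite measure on $\R^d$ is at most $d$ almost everywhere with respect to that measure. Hence $\mu(E(d))=1$, and Theorem \ref{thm:tau}(b) gives $\dim E(d)=d$.
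\end{proof}

\section{Nonequivalence of Ensembles}

In \cite[Thm.\ 4.4]{EHT}, the absence of a supporting line to the entropy is equivalent to the disjointness of microcanonical and canonical equilibrium states. To formulate the corresponding disjointness here, call a finite Borel measure $m$ on $K$ {\it canonical at $q\ge0$} if, for $m$-almost every $x$ and every $\ve>0$,
\[
m(B(x,r))\le r^{-\tau(q)-\ve}\mu(B(x,r))^q\quad\text{for all sufficiently small }r.
\]
For example, $\mu$ is canonical at $q=1$. Constructing such a measure on $E(\alpha)$ is the usual way of proving the formalism at $\alpha$.

Part (a) of our main theorem answers the question in the introduction. Part (b) gives the true spectrum on an interval, and part (c) is the statement at the level of states.

\begin{thm}\label{thm:main}
Assume Hypotheses {\rm\ref{hyp}}. For $P$-almost every $\theta$, the following conclusions hold for every $p$ that satisfies {\rm(\ref{eq:coex})} and $\sigma(\alpha_0)<\gamma$. Put
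\[
\Gamma=\{\alpha\in(\alpha_0,d):\ell(\alpha)<\gamma\}.
\]
If $\gamma=d$, the condition $\sigma(\alpha_0)<\gamma$ is automatic and $\Gamma=(\alpha_0,d)$.

{\rm(a)} $\Gamma$ is a nonempty interval contained in $[\tau'(\infty),\tau'(0+)]$, and
\[
f(\alpha)\le\uf(\alpha)\le\max\{\sigma(\alpha),\,2\ell(\alpha)-\gamma\}<\tau^*(\alpha)\quad\text{for all }\alpha\in\Gamma .
\]

{\rm(b)} The equation $\sigma(\alpha)=2\ell(\alpha)-\gamma$ has a unique solution $\alpha_1$ in $(\alpha_0,d)$, and $f=\uf=\sigma$ on $(\alpha_0,\alpha_1]$. Neither $f$ nor $\uf$ is concave on $(\alpha_0,d]$.

{\rm(c)} If $\alpha\in\Gamma$ and $m$ is canonical at some $q\ge0$, then $m(\uE(\alpha))=0$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:good} we may assume that $\theta$ is good. Recall that $\ell$ is strictly increasing, with $\ell(\alpha_0)=\sigma(\alpha_0)$ and $\ell(d)=d$. This proves the assertions about $\gamma=d$ and shows that $\Gamma$ is a nonempty interval.

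(a) The endpoints $\alpha_0$ and $d$ are the one-sided derivatives of the concave function $\tau$ at $q_0$, which gives the inclusion. For $\alpha\in\Gamma$ both $\sigma(\alpha)$ and $2\ell(\alpha)-\gamma$ are less than $\ell(\alpha)$. Now apply Theorem \ref{thm:upper} and (\ref{eq:hull}).

(b) On $[\alpha_0,d]$ we have $\sigma'\le q_0$, so $\sigma-2\ell+\gamma$ is strictly decreasing. Its value at $\alpha_0$ is $\gamma-\sigma(\alpha_0)>0$. Its value at $d$ is $\sigma(d)-2d+\gamma<0$. This gives $\alpha_1$, and Theorem \ref{thm:exact}(a) gives the formula.

Suppose that one of the two spectra were concave on $(\alpha_0,d]$. By Theorem \ref{thm:exact}(b), for every $a\in(\alpha_0,\alpha_1)$ the point $(\alpha_1,\sigma(\alpha_1))$ would lie on or above the chord from $(a,\sigma(a))$ to $(d,d)$. Letting $a\downarrow\alpha_0$ gives $\sigma(\alpha_1)\ge\ell(\alpha_1)$, which is false.

(c) At $m$-almost every point of $\uE(\alpha)$, the lower local dimension of $m$ is at least $q\alpha-\tau(q)\ge\tau^*(\alpha)$. If $m(\uE(\alpha))>0$, the mass distribution principle gives $\uf(\alpha)\ge\tau^*(\alpha)$, contrary to part (a).
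\end{proof}

Items 1--3 of Section \ref{sec:intro3} follow by applying Theorems \ref{thm:tau} and \ref{thm:main} to Example \ref{ex}(a) and exhausting the space of translations by cubes. For Bernoulli convolutions we obtain the following.

\begin{cor}\label{cor:bern}
{\rm(a)} For almost every $\lambda\in(1/2,0.668)$ and every $p$ satisfying {\rm(\ref{eq:bern})}, the measure $\mu_{\lambda,p}$ violates the multifractal formalism at every $\alpha\in(\alpha_0,1)$.

{\rm(b)} For almost every $\lambda\in(1/2,1)$ there is $p_\lambda>\lambda$ with the following property. For every $p\in(\lambda,p_\lambda)$, the measure $\mu_{\lambda,p}$ satisfies $f=\uf=\sigma<\tau^*$ on a nonempty interval $(\alpha_0,\alpha_1]$, and its spectra are not concave.
\end{cor}

\begin{proof}
Part (a) is Theorem \ref{thm:main} for Example \ref{ex}(b) with $\gamma=1$.

For part (b), exhaust $(1/2,1)$ by compact intervals, and let $\lambda$ be good for one of them, with exponent $\gamma>0$. It suffices to show that, as $p\downarrow\lambda$, condition (\ref{eq:bern}) eventually holds and $\sigma(\alpha_0)\to0$.

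Since $1-\lambda<\lambda$, the entropy of $(\lambda,1-\lambda)$ exceeds $\log(1/\lambda)$. This gives (\ref{eq:bern}) for $p$ slightly larger than $\lambda$. For every $q>1$ we also have $\lambda^q+(1-\lambda)^q<\lambda^{q-1}$, which says that $T(q)>q-1$ when $p=\lambda$. By continuity in $p$, it follows that $q_0\to\infty$ as $p\downarrow\lambda$. The weights (\ref{eq:w}) at $\beta=q_0$ are proportional to $(p^{q_0},(1-p)^{q_0})$, so they tend to $(1,0)$. By (\ref{eq:wids}), $\sigma(\alpha_0)\to0$.
\end{proof}

\begin{remark}
Two points are not settled here. First, on $(\alpha_1,d)$ we have only an upper bound for the spectrum. When $\gamma=d$ that bound refutes the formalism throughout the interval, but we do not know whether $f=\sigma$ there. Equality would give $f$ a jump at $d$. Second, the set of good parameters has full measure, but we do not exhibit an explicit member. In particular, we do not know whether exponential separation alone implies the conclusions of Theorem \ref{thm:main}.
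\end{remark}

\end{document}
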